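\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{main-theorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{old-thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\G{{\mathcal G}}
\def\NN{{\mathcal N}}
\def\O{{\mathcal O}}
\def\E{{\mathbb E}}
\def\Op{\operatorname{Op}}
\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}
\def\hks{h_{\mathrm{KS}}}

\begin{document}
\title[Entropy of semiclassical measures]{Semiclassical Measures on Hyperbolic Surfaces Have Entropy at Least $5/9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any compact hyperbolic surface, we show that every semiclassical measure $\mu$ of Laplace eigenfunctions satisfies
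\[ \hks(\mu)\geq 5/9 . \]
The same holds for quasimodes of width $o(h/\log(1/h))$. This improves the bound $1/2$ of Anantharaman--Nonnenmacher \cite{AN}, whose analogue for quantum cat maps is sharp. No arithmetic or genericity assumption is made.
\end{abstract}
\maketitle

\section{Introduction}

We begin with two consequences of our result. Let $X=\Gamma\backslash\mathbb H^2$ be a compact oriented surface of curvature $-1$, and consider a sequence of solutions of
\[ -h^2\Delta\psi_h=\psi_h,\qquad \|\psi_h\|_{L^2(X)}=1,\qquad h\to0 . \]
A probability measure $\mu$ on $S^*X$ is its \emph{semiclassical measure} if $\langle\Op_h(a)\psi_h,\psi_h\rangle\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*X)$. If $Z\subset S^*X$ is a Borel set of Hausdorff dimension at most $D\in[1,3)$, we show that
\[ \mu(Z)\leq\frac{8}{9(3-D)} . \]
Thus eigenfunctions cannot concentrate entirely on a set of dimension less than $19/9$.

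The second consequence concerns the surface itself. Every weak limit of the measures $|\psi_h|^2dx$ has an absolutely continuous part of mass at least $1/9$.

Both statements come from a lower bound on the Kolmogorov--Sinai entropy $\hks(\mu)$ of $\mu$ under the geodesic flow. This entropy lies in $[0,1]$, and it equals $1$ only for the Liouville measure.

\begin{main-theorem}
Let $\mu$ be the semiclassical measure of a sequence satisfying
\begin{equation}\label{quasi}
\|\psi_h\|_{L^2(X)}=1,\qquad \|(-h^2\Delta-1)\psi_h\|_{L^2(X)}=o\big(h/\log(1/h)\big).
\end{equation}
Then $\hks(\mu)\geq 5/9$.
\end{main-theorem}

The quantum unique ergodicity conjecture of Rudnick--Sarnak \cite{RS} asserts that $\hks(\mu)=1$ for eigenfunctions. Lindenstrauss \cite{Li} proved it for Hecke eigenfunctions on congruence surfaces. For a general surface, Anantharaman \cite{An} showed that the entropy is positive, and Anantharaman--Nonnenmacher \cite{AN} that it is at least $1/2$. Rivi\`ere \cite{Ri} obtained the corresponding bound in variable curvature. Dyatlov--Jin \cite{DJ} proved that $\mu$ has full support, which does not constrain its entropy.

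The value $1/2$ is an obstacle to any argument that applies equally to quantum cat maps, because the eigenfunctions of Faure--Nonnenmacher--De Bi\`evre \cite{FND} attain half of the maximal entropy. To go further one has to use nonlinearity. The closest work in this direction is that of Cohen--Dyatlov. In \cite{CD1} they prove an uncertainty principle for nonlinear phases with a small, inexplicit gain over the volume bound. That paper is used by Cohen--Li--Tao \cite{CLT}, and it is part of an announced work in progress on the entropy of semiclassical measures, which we have not seen. In \cite{CD2} they obtain an explicit gain for Ahlfors regular sets of dimension $1/2$. Our proof does not use these results.

We do not prove the conjecture, and we do not expect $5/9$ to be optimal. The width in \eqref{quasi}, however, cannot be relaxed to $\O(h/\log(1/h))$, by the examples of Eswarathasan--Nonnenmacher \cite{EN}.

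The proof reduces to two estimates on matrices built from M\"obius maps. We write such a map as
\[ g(x)=u+\frac{rx}{1-vx},\qquad u=u(g),\quad v=v(g),\quad r=r(g)>0, \]
and call $L(g)=-\log r(g)$ its \emph{length}. Let $M$ be a large parameter. An \emph{alphabet at scale $M$} is a finite indexed family of such maps, called \emph{letters}, with the following properties:
\begin{itemize}
\item each letter has $|u|,|v|\leq\frac14+\O(1/M)$ and $r\asymp1/M$;
\item an interval of length $1/M$ contains $u(g)$ for $\O(1)$ letters, and contains $v(g)$ for $\O(1)$ letters.
\end{itemize}
Letters will code geodesic segments of length $\log M$. Words are composed as maps. Fix $K\geq2$, alphabets $\A_1,\dots,\A_{2K}$ at scale $M$, and $\lambda\asymp M^K$. Define the matrix
\begin{equation}\label{Fdef}
F(q,p)=M^{-K/2}e^{i\lambda L(pq)},\qquad p\in\prod_{j=1}^K\A_j,\quad q\in\prod_{j=K+1}^{2K}\A_j .
\end{equation}

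The first estimate shows that $F$ is small if a run of very sparse alphabets is followed, $K$ steps later, by one alphabet that is slightly sparse.

\begin{theorem}\label{thm1}
Let $Q\subset\{1,\dots,K\}$ be an interval of $n<K$ integers, let $i$ be its last element, and put $\NN=\prod_{j\in Q}|\A_j|$. Then
\[ \|F\|^2\lesssim \frac{|\A_{i+K}|}{M}+M^4\min\big(\NN^5M^{-n},\ \NN^4M^{K-2n}\big)^{1/6}. \]
\end{theorem}

The second treats alphabets of intermediate size. For comparison, the Hilbert--Schmidt bound requires $a+b<1$.

\begin{theorem}\label{thm2}
There is an absolute integer $n_0$ with the following property. Let $K\geq2n_0$, let $Q\subset\{1,\dots,K\}$ be an interval of $n_0$ integers, and let $\frac15\leq b\leq\frac59$ and $a=\frac{10}9-b$. If
\[ |\A_j|\leq M^b,\qquad|\A_{j+K}|\leq M^a\qquad(j\in Q), \]
then $\|F\|\lesssim M^{-1}$.
\end{theorem}

To pass to the Main Theorem we measure time in units of $\log(1/h)$. The Phragm\'en--Lindel\"of principle produces an entropy profile $f(t)\in[0,1]$ whose mean is essentially at most $\hks(\mu)$. Theorems \ref{thm1} and \ref{thm2} force $f(t+1)$ to be large when $f$ is small at or before $t$. An elementary argument then shows that the mean of $f$ is at least $5/9$.

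In \S\ref{prelim} we state the known results that we use. In \S\ref{words} we prove a factorization property of $F$ and relate $F$ to operators on $X$. In \S\ref{random} we show that the length of a random word is spread almost evenly. Theorem \ref{thm1} is proved in \S\ref{proof1}, and Theorem \ref{thm2} and the Main Theorem in \S\ref{proof2}. The two consequences above are derived in \S\ref{appl}.

\section{Preliminaries}\label{prelim}

The constants in $\O$, $\lesssim$ and $\asymp$ may depend on $K$ and on the constants in the hypotheses, but never on $M$ or $h$. All words have a bounded number of letters, and $M$ is assumed large. Matrix norms are $\ell^2$ operator norms, and $\circ$ between matrices denotes the entrywise product.

\begin{lemma}\label{schur}
Let $\alpha(q)$ and $\beta(p)$ take values in fixed compact boxes. Let $\Psi$ be smooth, with uniformly bounded derivatives, on a fixed neighbourhood of their product. Then multiplying the entries of a matrix by $\Psi(\alpha(q),\beta(p))$ increases its norm by at most a constant factor.
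\end{lemma}
\begin{proof}
Cut off $\Psi$ and expand it in an absolutely convergent Fourier series. Each character multiplies the matrix on both sides by diagonal unitary matrices.
\end{proof}

We need two theorems from harmonic analysis.

\begin{old-thm}[Decoupling, Bourgain--Demeter \cite{BDe}]
Let $\gamma\subset\R^2$ be the graph, over a bounded interval, of a function with bounded $C^3$ norm and with second derivative bounded away from zero. Suppose that $\widehat f_j$ is supported within $\O(M^{-2})$ of an arc $\gamma_j\subset\gamma$ of length $\O(1/M)$, and that each arc of length $1/M$ meets $\O(1)$ of the $\gamma_j$. Then, for every $\epsilon>0$,
\[ \Big\|\sum f_j\Big\|_{L^6}\lesssim_\epsilon M^\epsilon\Big(\sum\|f_j\|_{L^6}^2\Big)^{1/2}. \]
\end{old-thm}

\begin{old-thm}[Bourgain \cite{Bo}; see {\cite[\S3]{BDy}} for this form]
For every $\kappa>0$ there are $k\in\mathbb N$ and $\epsilon>0$ with the following property. Let $\zeta_1,\dots,\zeta_k\asymp1$ be independent random variables, and let $|\eta|\geq1$. Suppose that $\mathbb P(\zeta_j\in J)\lesssim|J|^\kappa$ for all $j$ and all intervals $J$ with $|\eta|^{-1}\leq|J|\leq|\eta|^{-\epsilon}$. Then
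\[ \big|\E\,e^{i\eta\zeta_1\cdots\zeta_k}\big|\lesssim|\eta|^{-\epsilon}. \]
\end{old-thm}

Next we recall the calculus of Dyatlov--Zahl \cite{DZ}, in the form of \cite[\S2 and Appendix]{DJ}. Let $\Phi_t$ be the homogeneous geodesic flow. Let $H$ be a real, smooth, compactly supported function of $-h^2\Delta$ that equals its square root on $[1/16,16]$, and write $A(t)=e^{itH/h}Ae^{-itH/h}$.

For $\rho<1$, the class $S^s_\rho$ consists of compactly supported symbols on $T^*X\setminus0$ that lose nothing when differentiated along the weak stable foliation, and lose $h^{-\rho}$ for each other derivative. The class $S^u_\rho$ is defined in the same way from the weak unstable foliation. The corresponding quantizations $\Op^s$ and $\Op^u$ each satisfy
\begin{equation}\label{calc}
\Op(a)\Op(b)=\Op(ab)+o(1),\qquad\|\Op(a)\|\leq\sup|a|+o(1),
\end{equation}
with errors in operator norm. If $A=\Op_h(a)$ for a fixed $a\in C_c^\infty(\{\frac14<|\xi|<4\})$, then
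\begin{equation}\label{egorov}
A(t)=\Op^s(a\circ\Phi_t)+o(1),\qquad A(-t)=\Op^u(a\circ\Phi_{-t})+o(1),
\end{equation}
uniformly for $0\leq t\leq\rho\log(1/h)$.

The following reduction to the boundary circle is carried out in \cite[\S5]{DJ}, following \cite[\S4]{DZ}. Porosity enters there only afterwards, to estimate the right hand side.

\begin{proposition}\label{boundary}
Let $a_-\in S^s_\rho$ and $a_+\in S^u_\rho$ be supported in $\{\frac12\leq|\xi|\leq2\}$. Let $U\subset T^*X\setminus0$ be a sufficiently small open set, lifted to $T^*\mathbb H^2$, and fix $c\in C_c^\infty(U)$. Let $\Omega_-\subset\mathbb S^1$ be the $h^\rho$-neighbourhood of the forward endpoints of $U\cap\supp a_-$, and $\Omega_+$ that of the backward endpoints of $U\cap\supp a_+$. Then
\[ \|\Op^s(a_-)\Op_h(c)\Op^u(a_+)\|\lesssim\sup_{1/4\leq w\leq4}\|1_{\Omega_-}\mathcal B_w1_{\Omega_+}\|_{L^2\to L^2}+\O(h^\infty). \]
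Here $\mathcal B_w$ has kernel $h^{-1/2}|y-y'|^{2iw/h}\chi(y,y')$, for a fixed smooth $\chi$ supported off the diagonal.
\end{proposition}

Finally, we express entropy through a single observable. For a function $V$ on $S^*X$, extended homogeneously of degree $0$, put $V_\ell=\ell^{-1}\int_0^\ell V\circ\Phi_t\,dt$.

\begin{lemma}\label{potential}
Let $\mu$ be an invariant probability measure and $\epsilon>0$. There is a real $V\in C^\infty(S^*X)$ with $\int V\,d\mu\leq\hks(\mu)+\epsilon$ and the following property. For each $c>0$, uniformly over $(\ell,c)$-separated sets $E$,
\begin{equation}\label{pressure}
\sum_{z\in E}e^{-\ell V_\ell(z)}\leq e^{o(\ell)},\qquad\ell\to\infty .
\end{equation}
\end{lemma}
\begin{proof}
Entropy is affine and upper semicontinuous. The dual variational principle \cite[Theorem 9.12]{Wa} therefore gives $\hks(\mu)=\inf_\phi(\Pr(\phi)-\int\phi\,d\mu)$, where $\Pr$ is the topological pressure. Choose a smooth $\phi$ within $\epsilon$ of the infimum, and let $V=\Pr(\phi)-\phi$. Then $\Pr(-V)=0$, which gives \eqref{pressure}.
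\end{proof}

\section{M\"obius Words and the Geodesic Flow}\label{words}

\subsection{Words}
Let $g^t$ be the map obtained from $g$ by exchanging $u$ and $v$. Then $g^t(y)=1/g^{-1}(1/y)$, so $(gg')^t=g'^tg^t$. Direct computation gives
\begin{gather}
1-y\,g(x)=\frac{(1-u(g)y)(1-x\,g^t(y))}{1-v(g)x},\label{cov}\\
u(gg')=g(u(g')),\qquad v(gg')=g'^t(v(g)),\label{uv}\\
L(gg')=L(g)+L(g')+2\log\big(1-v(g)u(g')\big).\label{L2}
\end{gather}
Hence, for three words,
\begin{gather}
L(pmq)=L(pm)+L(mq)-L(m)+2\log\big(1-r(m)\tilde v\tilde u\big),\label{L3}\\
\tilde v=\frac{v(p)}{1-u(m)v(p)},\qquad\tilde u=\frac{u(q)}{1-v(m)u(q)}.\label{tilde}
\end{gather}

By \eqref{uv}, the first $j$ letters of a word $w$ determine $u(w)$ up to $\O(M^{-j})$. Conversely, if $u(w)$ is known up to $\O(M^{-j})$, there are $\O(1)$ choices for the first $j$ letters. Indeed, there are $\O(1)$ choices for the first letter, and we can apply its inverse and continue. The same statements hold for $v(w)$ and the last $j$ letters. This proves the next lemma.

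\begin{lemma}\label{count}
A product of $n$ alphabets at scale $M$ is an alphabet at scale $M^n$. Let $J$ be an interval of length $s\gtrsim M^{-n}$.

(a) If each factor has at most $M^a$ letters, where $0\leq a\leq1$, then $\O(M(M^ns)^a)$ words have $u(w)\in J$.

(b) If each factor has at least $M^{1/3}$ letters, then the proportion of words with $u(w)\in J$ is $\O((Ms)^{1/3})$.

The same bounds hold for $v(w)$.
\end{lemma}

\subsection{Local matrices}
For an interval $I$ of integers write $\A_I=\prod_{j\in I}\A_j$. Let $Q=(i,i+n]\subset(0,K]$. A \emph{base} for $Q$ is a word $m\in\A_{(i+n,i+K]}$. Define
\[ F_{Q,m}(q,p)=M^{-n/2}e^{i\lambda L(pmq)},\qquad p\in\A_Q,\quad q\in\A_{Q+K}. \]
For $Q=(0,K]$ the base is empty and we recover $F$.

Suppose that $n\leq K/2$, and put $N=M^n$. Then $\lambda r(m)^2\lesssim1$. By \eqref{L3} and Lemma \ref{schur},
\begin{equation}\label{linear}
\|F_{Q,m}\|\asymp\Big\|\big(N^{-1/2}e^{-iN\theta\tilde v\tilde u}\big)_{q,p}\Big\|,\qquad\theta=\frac{2\lambda r(m)}N\asymp1 .
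\end{equation}
By Lemma \ref{schur} again, \eqref{linear} stays true if $\theta$, $u(m)$ and $v(m)$ are changed by $\O(1/N)$ on the right. The points $\tilde u$, and also the points $\tilde v$, are $1/N$-separated up to bounded multiplicity. The large sieve inequality therefore gives $\|F_{Q,m}\|\lesssim1$.

Now let $Q$ be arbitrary and partition it into consecutive intervals $Q_1,\dots,Q_k$. Each word $pmq$ contains, as a subword, a base $m_j$ for $Q_j$.

\begin{proposition}\label{factor}
For any functions $e_j$ on the bases of $Q_j$,
\[ \Big\|F_{Q,m}\circ\prod_{j=1}^ke_j(m_j)\Big\|\lesssim\prod_{j=1}^k\max_{m'}|e_j(m')|\,\|F_{Q_j,m'}\|. \]
In particular, all local matrices have norm $\O(1)$, and
\begin{equation}\label{localize}
\|F_{Q,m}\|\lesssim\max_{m'}\|F_{Q',m'}\|\qquad\text{for every interval }Q'\subset Q .
\end{equation}
\end{proposition}
\begin{proof}
Write $Q_j=(i_{j-1},i_j]$ and $w=pmq$, and let $w_I$ be the subword in positions $I$. Repeated use of \eqref{L3} gives
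\[ L(w)=\sum_{j=1}^kL\big(w_{(i_{j-1},i_j+K]}\big)-\sum_{j=1}^{k-1}L\big(w_{(i_j,i_j+K]}\big)+\sum_{j=1}^{k-1}\mathcal E_j . \]
Here $\mathcal E_j$ is the logarithmic term in \eqref{L3} for the middle word $w_{(i_j,i_j+K]}$. This word has $K$ letters, so $\lambda r\asymp1$ for it.

By \eqref{uv} and \eqref{L2}, $\lambda\mathcal E_j$ is a smooth function, with bounded derivatives, of the parameters $u$, $v$ and $M^lr$ of finitely many subwords of $p$ and of $q$, where $l$ is the number of letters in the subword. Lemma \ref{schur} allows us to drop these terms.

What remains is a product $T_kD_{k-1}\cdots D_1T_1$. To describe the factors, let $\mathcal H_j$ be $\ell^2$ of the words in positions $(i_j,i_j+K]$ that extend $m$. The operator $D_j$ is diagonal and unitary on $\mathcal H_j$. The operator $T_j:\mathcal H_{j-1}\to\mathcal H_j$ preserves the common subword $m'$, and its blocks are $e_j(m')F_{Q_j,m'}$. This gives the estimate.

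Partitioning into single points shows that all local matrices are bounded, and \eqref{localize} follows.
\end{proof}

\subsection{Coding}
Identify $S^*X$ with $\Gamma\backslash G$, where $G=\mathrm{PSL}_2(\R)$, so that $\Phi_t$ is right multiplication by $\mathsf a_t(x)=e^{-t}x$. The forward and backward endpoints of $g\in G$ are then $g(0)$ and $g(\infty)$.

Fix a left invariant metric on $G$, and $c>0$ such that distinct points of any $\Gamma$-orbit are at least $10c$ apart. Choose a neighbourhood $O$ of the identity of diameter less than $c$, with $|o(0)|\leq\frac18$ and $|1/o(\infty)|\leq\frac18$ for $o\in O\cup O^{-1}$. Cover $S^*X$ by finitely many sets $\Gamma k_\alpha O$.

Let $M=e^\ell$. If $z=\Gamma k_\alpha o$ with $o\in O$, and $\Phi_\ell z\in\Gamma k_{\alpha'}O$, then
\[ o\,\mathsf a_\ell=g\,o',\qquad g\in k_\alpha^{-1}\Gamma k_{\alpha'},\quad o'\in O . \]
We say that $g$ \emph{codes} $z$. Given $V$ as in Lemma \ref{potential}, let $\G(\sigma)$ be the set of $g$ that code some $z$ with $V_\ell(z)\leq\sigma$.

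\begin{lemma}\label{coding}
The set $\G(\sigma)$ is an alphabet at scale $M$, and $|\G(\sigma)|\leq M^{\min(1,\sigma)+o(1)}$.
\end{lemma}
\begin{proof}
Since $g=o\,\mathsf a_\ell o'^{-1}$, we have
\[ u(g)=o(0)+\O(1/M),\qquad v(g)=1/o'(\infty)+\O(1/M),\qquad r(g)\asymp1/M. \]
Fix $\alpha$ and $\alpha'$. If $|u(g)-u(g')|\leq1/M$, then $g^{-1}g'$ lies in a bounded subset of the discrete group $k_{\alpha'}^{-1}\Gamma k_{\alpha'}$. If $|v(g)-v(g')|\leq1/M$, then $g'g^{-1}$ lies in a bounded subset of $k_\alpha^{-1}\Gamma k_\alpha$. So $\G(\sigma)$ is an alphabet, and in particular it has $\O(M)$ letters.

Consider points coded by distinct letters with the same $\alpha,\alpha'$. Their lifted orbits start less than $c$ apart and end more than $c$ apart. At some time the distance is exactly $c$, both in $G$ and in $\Gamma\backslash G$. The points are thus $(\ell,c)$-separated, and \eqref{pressure} bounds their number by $M^{\sigma+o(1)}$.
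\end{proof}

Fix $K\geq2$ and numbers $\sigma_2,\dots,\sigma_{2K-1}$, and take $M=e^\ell=h^{-1/K}$. Put $\A_j=\G(\sigma_j)$ for $1<j<2K$. Let $\A_1=\A_{2K}$ consist of the maps with $r=1/M$ and $u=v\in M^{-1}\mathbb Z\cap[-\frac14,\frac14]$.

\begin{proposition}\label{reduce}
Let $1-1/K<\rho<1$, and let $a_\pm$ be as in Proposition \ref{boundary}. Suppose that the inequality
\[ V_\ell\circ\Phi_{(j-K-1)\ell}\leq\sigma_j \]
holds on $\supp a_-$ for $K<j<2K$, and on $\supp a_+$ for $1<j\leq K$. Then, for the alphabets just defined,
\[ \|\Op^s(a_-)\Op^u(a_+)\|\lesssim\sup_{1/4\leq h\lambda\leq4}\|F\|+\O(h^\infty). \]
\end{proposition}
\begin{proof}
Insert a microlocal partition of unity between the two factors. We may then apply Proposition \ref{boundary} with $U$ lying over one set $\Gamma k_\alpha O$. Use $k_\alpha$ to choose coordinates on $\mathbb H^2$. For $z=\Gamma k_\alpha o$, parametrize the endpoints by $x=o(0)$ and $y=1/o(\infty)$.

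Coding the successive segments of the orbit of $z$ gives
\[ x\in g_{K+1}\cdots g_{2K-1}\big([-\tfrac18,\tfrac18]\big)\ \text{ on }\supp a_-,\qquad y\in(g_2\cdots g_K)^t\big([-\tfrac18,\tfrac18]\big)\ \text{ on }\supp a_+, \]
with $g_j\in\A_j$. These maps contract by $\asymp h^{1-1/K}\gg h^\rho$. So the $h^\rho$-neighbourhoods of these sets lie in the corresponding images of $[-\frac15,\frac15]$. Hence $\Omega_-$ is covered by the intervals $u(q)+h[-C,C]$, and $\Omega_+$ by the intervals $v(p)+h[-C,C]$, with $p,q$ as in \eqref{Fdef}.

Up to smooth amplitudes and unimodular functions of one variable, the kernel of $\mathcal B_w$ in these coordinates is $h^{-1/2}(1-xy)^{2i\lambda}$, where $\lambda=w/h$. Its restricted norm is therefore at most
\[ C\sup_{|s|,|s'|\leq C}\Big\|\Big(h^{1/2}\big(1-(u(q)+hs)(v(p)+hs')\big)^{2i\lambda}\Big)_{q,p}\Big\|. \]
By Lemma \ref{schur} we may set $s=s'=0$. By \eqref{L2} the resulting norm is $\|F\|$.
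\end{proof}

\section{The Length of a Random Word}\label{random}

Here we use the nonlinear term in \eqref{L2}. Steps 1 and 2 below adapt the Fourier decay argument of Bourgain--Dyatlov \cite{BDy} to alphabets that vary with $M$.

\begin{proposition}\label{flat}
There are absolute integers $n\geq1000$ and $d\geq n$ with the following property. Let $w$ be uniformly distributed in a product of $d$ alphabets at scale $M$, each with at least $M^{1/3}$ letters. Let $s,s'$ be fixed words, possibly empty, and put $N=M^n$. Then every interval $J$ of length $1/N$ satisfies
\[ \mathbb P\big(L(sws')\in J\big)\lesssim N^{-19/20}. \]
\end{proposition}
\begin{proof}
Take $k$ and $\epsilon$ from Bourgain's theorem with $\kappa=1/48$. Fix an integer $d_0\geq\max(100,10/\epsilon)$, and set
\[ n=20(4k+3)d_0,\qquad d=6n^2+n. \]
All estimates below are uniform in the letters that are held fixed.

\emph{Step 1.} If $z$ is a random word of $2d_0$ letters, then
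\begin{equation}\label{nonconc}
\mathbb P\big(L(szs')\in J\big)\lesssim|J|^{1/48},\qquad M^{-2d_0}\leq|J|\leq M^{-4}.
\end{equation}
Call this probability $\pi$. Split $z=z_1z_2$ into halves, and put $v=v(sz_1)$ and $u=u(z_2s')$. Take independent copies of both halves, giving $v'$ and $u'$. By Cauchy--Schwarz, all four resulting lengths lie in $J$ with probability at least $\pi^4$. By \eqref{L2}, their alternating sum has modulus $\asymp|v-v'||u-u'|$. One of these two factors must then be $\O(|J|^{1/2})$. Lemma \ref{count}(b) gives
\[ \pi^4\lesssim(M|J|^{1/2})^{1/3}\leq|J|^{1/12}. \]

\emph{Step 2.} If $z$ is a random word of $2n$ letters, then
\begin{equation}\label{decay}
\big|\E\,e^{itL(szs')}\big|\lesssim M^{-1},\qquad N^{1/20}\leq|t|\leq N .
\end{equation}
Choose the integer $l$ with $M^{l+d_0}\leq|t|<M^{l+d_0+1}$. Then $(4k+2)d_0\leq l\leq n-d_0$. After fixing surplus letters and absorbing them into $s'$, we may assume that $z=w_1mw_2$, where $w_1$ and $w_2$ have $d_0$ letters and $m$ has $l$ letters.

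Apply \eqref{L3} to $sw_1$, $m$ and $w_2s'$. Linearizing the logarithm changes the phase by $\O(|t|M^{-2l})=\O(M^{-5})$. Cauchy--Schwarz in $w_1$ and in $w_2$, followed by Jensen's inequality in $m$, gives
\begin{equation}\label{box}
\big|\E\,e^{itL(szs')}\big|^4\lesssim\E\exp\big(-2itr(m)(\tilde v-\tilde v')(\tilde u-\tilde u')\big)+M^{-5}.
\end{equation}
Primes refer to independent copies of $w_1$ and $w_2$.

Put $v=v(sw_1)$ and $u=u(w_2s')$. By Lemma \ref{count}(b), outside an event of probability $\O(M^{-8})$ both $|v-v'|$ and $|u-u'|$ are at least $M^{-d_0/4}$. Fix the four outer words with this property.

Write $m=s_0z_1s_1\cdots z_ks_k$, where each $z_j$ has $2d_0$ letters and each $s_j$ has at least $2d_0$. Fix the $s_j$. Then $u(m)$ and $v(m)$ are constant up to $\O(M^{-2d_0})$, and \eqref{L3} gives
\[ L(m)=\mathrm{const}+\sum_{j=1}^kL(s_{j-1}z_js_j)+\O(M^{-2d_0}). \]
Let $\zeta_j\asymp1$ be $r(s_{j-1}z_js_j)$ multiplied by the appropriate power of $M$. The $\zeta_j$ are independent, and the phase in \eqref{box} equals
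\[ \eta\zeta_1\cdots\zeta_k+\O(M^{1-d_0}),\qquad M^{d_0/2}\lesssim|\eta|\lesssim M^{d_0+1}, \]
with $\eta$ constant. The range $[|\eta|^{-1},|\eta|^{-\epsilon}]$ lies inside the range in \eqref{nonconc}. Bourgain's theorem bounds the expectation by $\O(M^{-5})$, which proves \eqref{decay}.

\emph{Step 3.} Write $sws'=s_0z_1s_1\cdots z_{2n}s_{2n}$, where each $z_j$ consists of $2n$ letters of $w$ and each $s_j$ has at least $n$ letters. Fix the $s_j$. By \eqref{L3},
\[ L(sws')=\mathrm{const}+Y+\O(1/N),\qquad Y=\sum_{j=1}^{2n}L(s_{j-1}z_js_j). \]
The summands are independent. So \eqref{decay} gives $|\E\,e^{itY}|\lesssim N^{-2}$ for $N^{1/20}\leq|t|\leq N$. Majorize an interval of length $\O(1/N)$ by a nonnegative function with Fourier support in $[-N,N]$. This shows that $Y$ lies in it with probability
\[ \lesssim N^{-1}\int_{-N}^N|\E\,e^{itY}|\,dt\lesssim N^{-19/20}.\qedhere \]
\end{proof}

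\section{Proof of Theorem \ref{thm1}}\label{proof1}

The main step is a sixth moment estimate. Let $\mathcal C_1,\dots,\mathcal C_n$ be the alphabets in positions $Q+K$. For $0\leq j<n$ define
\[ G_j(y,y')=M^{-(n-j)}\sum_{q\in\mathcal C_{j+1}\times\cdots\times\mathcal C_n}\left(\frac{1-y\,u(q)}{1-y'u(q)}\right)^{2i\lambda}. \]
Then $|G_j|\lesssim1$. Group the terms by their first letter, so that $G_j=\sum_{g\in\mathcal C_{j+1}}G_{j,g}$. By \eqref{cov},
\begin{equation}\label{rescale}
|G_{j,g}(y,y')|=M^{-1}|G_{j+1}(g^ty,g^ty')| .
\end{equation}

For $\delta\lesssim1$, let $D(\delta)$ denote a region
\[ \{|y|,|y'|\leq\tfrac12,\ |y-y'|\asymp\delta\}. \]
The constants in $\asymp$ may be enlarged at each of the finitely many steps below. On $D(\delta)$ we use the coordinates
\begin{equation}\label{zcoord}
z=\big(\lambda(y'-y),\ \lambda\delta\,y\big).
\end{equation}

\begin{lemma}\label{step}
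If $\lambda\delta\gtrsim M^6$ and $j+1<n$, then for every $\epsilon>0$,
\[ \int_{D(\delta)}|G_j|^6\,dy\,dy'\lesssim M^{-2+\epsilon}\int_{D(\delta/M)}|G_{j+1}|^6\,dy\,dy'+\O(M^{-\infty}). \]
The same bound holds if $|G_j|$ is replaced by its supremum over each unit square of the integer grid in $z$.
\end{lemma}
\begin{proof}
The terms of $G_j$ have phases $\phi_x=2\lambda\log\frac{1-xy}{1-xy'}$, with $|x|\leq\frac13$. Put $t=x/(1-xy')$. Then
\[ \nabla_z\phi_x=\left(2t,\ 2\,\frac{y'-y}{\delta}\cdot\frac{t^2}{1+(y'-y)t}\right), \]
and the derivatives of $\phi_x$ in $z$ of order $k\geq2$ are $\O((\lambda\delta)^{1-k})$. We have $1+(y'-y)t\asymp1$, and
\[ \partial_t^2\,\frac{t^2}{1+(y'-y)t}=\frac{2}{(1+(y'-y)t)^3}. \]
So for fixed $z$ the gradient traces a curve that satisfies the hypotheses of the decoupling theorem uniformly.

Cover $D(\delta)$ by squares of side $M^3$ in $z$. For a square with centre $z_0$, let $\chi$ be a rescaled cutoff equal to $1$ on it and supported on its double. Since $\lambda\delta\gtrsim M^6$,
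\[ \chi e^{i\phi_x}=e^{i\nabla\phi_x(z_0)\cdot z}\,b_x\big((z-z_0)/M^3\big), \]
with $b_x$ bounded in $C_c^\infty$. Up to $\O(M^{-\infty})$, this function has Fourier support within $M^{-2}$ of $\nabla\phi_x(z_0)$.

In $G_{j,g}$ we have $x=u(g)+\O(1/M)$, and the points $u(g)$ are separated. Decoupling, followed by H\"older's inequality for the $\O(M)$ letters, gives
\[ \int|\chi G_j|^6\lesssim M^{2+\epsilon}\sum_g\int|\chi G_{j,g}|^6+\O(M^{-\infty}). \]
Up to the same error, $\chi G_j$ has Fourier support in a bounded set. By Bernstein's inequality, the left hand side also controls the sum of $\sup|\chi G_j|^6$ over unit squares.

Sum over the large squares and use \eqref{rescale}. The substitution $(y,y')\mapsto(g^ty,g^ty')$ contributes a factor $\asymp M^2$ and maps into $D(\delta/M)$. Its images have bounded overlap, because $g^ty=v(g)+\O(1/M)$ and the points $v(g)$ are separated too. The total factor is $M^{2+\epsilon}M^{-6}M^2$.
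\end{proof}

Suppose that $M^{n-1}\lesssim\lambda\delta\lesssim M^n$. If $n>6$, apply Lemma \ref{step} $n-6$ times with $\epsilon=1/n$. The last region has area $\O(M^6/\lambda)$. Since $dz=\lambda^2\delta\,dy\,dy'$, we obtain
\begin{equation}\label{sixth}
\sum_{\square}\sup_{\square\cap D(\delta)}|G_0|^6\lesssim\lambda^2\delta\cdot M^{-2(n-6)+1}\cdot\frac{M^6}\lambda\lesssim M^{19-n},
\end{equation}
where $\square$ runs over the unit squares. For $n\leq6$ the final bound is trivial, since there are $\O(M^{2n})$ squares.

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{localize} it is enough to bound $\|F_{Q,m}^*F_{Q,m}\|$ for each base $m$. Divide the columns $p$ into classes according to which interval $[k/M,(k+1)/M)$ contains $v(p)$. Call two columns \emph{near} if their classes are equal or adjacent, and \emph{far} otherwise.

Within one class there are $\O(1)$ choices for the last letter of $p$. Fix that letter, and apply \eqref{localize} with $Q'=\{i\}$ and with $\A_i$ replaced by that single letter. The resulting local matrices have one column, of squared norm $|\A_{i+K}|/M$. So the restriction of $F_{Q,m}$ to one class has squared norm $\O(|\A_{i+K}|/M)$. The near part of $F_{Q,m}^*F_{Q,m}$ is block tridiagonal, and hence satisfies the same bound.

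Let $E$ be the far part, and put $y_p=v(pm)$. By \eqref{L2}, its nonzero entries satisfy
\[ |E(p,p')|=|G_0(y_p,y_{p'})|,\qquad M^{n-1}\lesssim\lambda|y_p-y_{p'}|\lesssim M^n . \]
Split this range into $\O(\log M)$ dyadic ranges $|y_p-y_{p'}|\asymp\delta$.

An interval of length $1/\lambda$ contains $\O(1)$ of the points $y_p$. So for fixed $p$, a unit square in the coordinates \eqref{zcoord} contains $\O(1)$ pairs $(y_p,y_{p'})$. When $p$ also varies, it contains $\O(1/\delta)=\O(M^{K-n+1})$ pairs. By \eqref{sixth},
\[ \max_p\sum_{p'}|E(p,p')|^6\lesssim M^{20-n},\qquad\sum_{p,p'}|E(p,p')|^6\lesssim M^{21+K-2n}. \]
The matrix $E$ is Hermitian of size $\NN$. Schur's test and H\"older's inequality give $\|E\|\lesssim(\NN^5M^{20-n})^{1/6}$. The Hilbert--Schmidt norm and H\"older's inequality give $\|E\|\lesssim(\NN^4M^{21+K-2n})^{1/6}$.
\end{proof}

\begin{remark}
Pointwise, \eqref{sixth} saves the sixth root of the frequency $M^n$. This is the exponent known for Fourier coefficients of automorphic forms and for twisted horocycle integrals \cite{Go,BR,FFT}. The pointwise bound alone would give $\NN^6M^{-n}$ in Theorem \ref{thm1}.
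\end{remark}

\section{Proof of Theorem \ref{thm2} and the Main Theorem}\label{proof2}

\subsection{Proof of Theorem \ref{thm2}}
We first show that a local matrix is small for most lengths of its base. We then show that very few words have exceptional bases at all positions and all scales. In this subsection $n$ and $d$ are the integers from Proposition \ref{flat}. The first lemma is a fourth moment estimate, in the spirit of the additive energy bounds in \cite{DZ,CD1}.

\begin{lemma}\label{test}
Let $T\subset Q$ be an interval of $nl$ integers, where $l\geq1$ is an integer, and put $N=M^{nl}$. Call a base $m$ for $T$ \emph{bad} if $\|F_{T,m}\|>N^{-1/200}$. Fix $u_0,v_0\in[-\frac13,\frac13]$. Then the lengths $L(m)$ of the bad bases with
\[ u(m)=u_0+\O(1/N),\qquad v(m)=v_0+\O(1/N) \]
can be covered by $\O(N^{9/10})$ intervals of length $1/N$.
\end{lemma}
\begin{proof}
Note that $N\geq M^{1000}$. Define $\tilde v_p$ and $\tilde u_q$ by \eqref{tilde}, using $u_0,v_0$ in place of $u(m),v(m)$. The matrix on the right of \eqref{linear} has Gram matrix
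\[ E_\theta(p,p')=N^{-1}\sum_qe^{iN\theta(\tilde v_p-\tilde v_{p'})\tilde u_q}. \]
Its entries have modulus at most $N^{a-1}$. Consider first the entries with $|\tilde v_p-\tilde v_{p'}|\leq N^{-2/3}$. By Lemma \ref{count}(a) and Schur's test, this part has norm
\[ \lesssim MN^{a-1+b/3}\leq MN^{-1/45}\leq N^{-1/50}. \]

Let $\chi\geq0$ be a smooth cutoff equal to $1$ near the range of $\theta$. If $|\tilde v_p-\tilde v_{p'}|\asymp s$, expanding the square and using Lemma \ref{count}(a) gives
\[ \int\chi(\theta)|E_\theta(p,p')|^2d\theta\lesssim N^{-2}\sum_{q,q'}\big(1+Ns|\tilde u_q-\tilde u_{q'}|\big)^{-2}\lesssim MN^{a-2}s^{-a}. \]
There are $\O(MN^{2b}s^b)$ such pairs $p,p'$. We sum over dyadic $s\geq N^{-2/3}$, using $a\geq b$. The squared Hilbert--Schmidt norm of the remaining part then has integral
\[ \lesssim M^2N^{(5a+4b)/3-2}\log N\leq M^2N^{-29/135}\log N\lesssim N^{-1/5}. \]

By Chebyshev's inequality, $\|E_\theta\|\lesssim N^{-1/50}$ outside a set of measure $\O(N^{-1/10})$. Let $m$ be a bad base as in the statement. By \eqref{linear} and its stability under perturbation, the whole $1/N$-neighbourhood of $2\lambda e^{-L(m)}/N$ lies in this exceptional set. The lemma follows.
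\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put
\[ \Lambda=60(d+2n),\qquad n_0=\Lambda^{100\Lambda}. \]
By \eqref{localize} it is enough to bound $\|F_{Q,m_0}\|$ for a fixed base $m_0$. This base has at least $n_0$ letters.

Divide $Q$ repeatedly into $\Lambda$ equal intervals, obtaining a tree of depth $100\Lambda$. Divide the children of each internal node into $60$ consecutive groups of $d+2n$ children. In each group call the first $d$ children the \emph{seed} and the next $n$ the \emph{spacer}. Call the union of the last $n$ children a \emph{test}.

Each word $pm_0q$ contains a base for each test $T$. Let $e_T(q,p)$ be $1$ if this base is bad, and $0$ otherwise.

\emph{Step 1: words with a base that is not bad.} List the tests as $T_1,T_2,\dots$ in order of nonincreasing size, and write
\[ 1=\prod_je_{T_j}+\sum_j(1-e_{T_j})\prod_{i<j}e_{T_i}. \]
For the $j$th term of the sum, cut $Q$ at the endpoints of $T_1,\dots,T_j$. None of these endpoints is interior to $T_j$, so $T_j$ is one of the pieces.

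The base of any piece inside $T_i$ contains the base of $T_i$. Thus each $e_{T_i}$ is a function of the base of one piece. By Proposition \ref{factor}, this term contributes $\O(M^{-|T_j|/200})=\O(M^{-5})$ to the norm. The number of terms is an absolute constant.

\emph{Step 2: reduction to a count.} Fix $p$, and let $W$ be the set of $q$ for which all $e_T(q,p)$ equal $1$. We claim that
\begin{equation}\label{Wcount}
|W|\leq M^{2n_0/5}.
\end{equation}
Given this, the squared Hilbert--Schmidt norm of $F_{Q,m_0}\circ\prod_Te_T$ is at most
\[ M^{n_0(-1+5/9+2/5)}=M^{-2n_0/45}, \]
and the theorem follows.

Suppose that \eqref{Wcount} fails. We look for a node on which $W$ is almost a product. This is a simple form of the entropy decrement idea (compare \cite{Ta}).

For a node $P$, let $W_P$ be the projection of $W$ to the positions $P+K$, and write $|W_P|=M^{\omega(P)|P|}$. Then $\omega\leq1$ and $\omega(Q)>\frac25$. Also, $\omega(P)$ is at most the average of $\omega$ over the children of $P$. Choose $P$ to maximize
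\[ \omega(P)-\frac{\operatorname{depth}(P)}{100\Lambda}. \]
Then $\omega(P)>\frac25$ and $P$ has depth at most $60\Lambda$, so it has children $P_1,\dots,P_\Lambda$. By maximality, $\omega(P_j)\leq\omega(P)+1/(100\Lambda)$. Together with the inequality for the average, this gives $\omega(P_j)\geq\omega(P)-\frac1{100}>\frac13$.

Put $M_1=M^{|P_1|}$ and $N=M_1^n$. Each $W_{P_j}$ is an alphabet at scale $M_1$ with at least $M_1^{1/3}$ letters. For the uniform probability on $\prod_jW_{P_j}$ we have
\begin{equation}\label{dense}
\mathbb P(W_P)\geq M_1^{-1/100}.
\end{equation}

\emph{Step 3: the tests of $P$.} Let $T$ be one of the $60$ tests formed from the children of $P$. Its base has the form
\[ m=p_T\,m_0\,z\,w_T . \]
Here $p_T$ is the part of $p$ after $T$, the word $z$ is the part of $q$ before $P+K$, and $w_T$ is the part of $q$ in $P+K$ that precedes $T+K$. Since $r(m_0)\lesssim1/N$, formulas \eqref{uv}--\eqref{L3} give $u(m)=u(p_Tm_0)+\O(1/N)$ and
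\[ L(m)=L(p_Tm_0)-L(m_0)+L(w_T)+\Big[L(m_0z)+2\log\big(1-v(m_0z)u(w_T)\big)\Big]+\O(1/N). \]
Moreover, up to $\O(1/N)$, the spacer preceding $T$ determines $v(m)$.

The $60$ words $w_T$ share their first $n$ letters at scale $M_1$. So the bracket is the same for all of them, up to $\O(1/N)$. It ranges over an interval of bounded length, and can therefore be replaced by one of $\O(N)$ values $\tau$.

By Lemma \ref{test}, every element of $W_P$ satisfies, for some such $\tau$, the $60$ conditions
\begin{equation}\label{conditions}
L(w_T)\in J_{T,\tau}.
\end{equation}
Here $J_{T,\tau}$ is a union of $\O(N^{9/10})$ intervals of length $1/N$, and it depends on $q$ only through the spacer preceding $T$.

Fix $\tau$. Condition on the groups before the one containing $T$, and on its spacer. Proposition \ref{flat}, applied to the seed at scale $M_1$, shows that \eqref{conditions} has conditional probability $\O(N^{-1/20})$. Treating the groups in order and summing over $\tau$, we obtain
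\[ \mathbb P(W_P)\lesssim N\cdot N^{-60/20}=N^{-2}. \]
For large $M$ this contradicts \eqref{dense}. This proves \eqref{Wcount}.
\end{proof}

\subsection{Proof of the Main Theorem}
The constant $5/9$ comes from the following lemma.

\begin{lemma}\label{profile}
Let $R>5$, and let $f:[0,R]\to[0,1]$ be measurable. Suppose that for almost every $t\in(2,R-3)$ the following hold.

(i) If $\int_{t-l}^tf<l/5$ for some $l\in(0,1]$, or if $\int_{t-1}^tf<1/4$, then $f(t+1)=1$.

(ii) If $\frac15\leq f(t)<\frac59$, then $f(t)+f(t+1)\geq\frac{10}9$.

Then $\int_0^Rf\geq\frac59R-4$.
\end{lemma}
\begin{proof}
Let $S\subset(2,R-3)$ be the open set on which the hypothesis of (i) holds, and let $(s,t)$ be one of its components. By (i), $f=1$ almost everywhere on $(s+1,t)$. Hence $\int_s^tf\geq t-s-1$.

If $t<R-3$, then $t\notin S$. When $t-s\leq1$, this gives $\int_s^tf\geq(t-s)/5$. When $t-s>1$, it gives
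\[ \int_s^tf\geq\max\big(\tfrac14,\ t-s-1\big)\geq\tfrac15(t-s). \]
At most one component ends at $R-3$. Summing over the components, we find $\int_Sf\geq|S|/5-1$. Therefore
\[ \int_S\big(\tfrac59-f\big)_+\leq\tfrac59\int_S(1-f)\leq\tfrac49|S|+1=\int_S\big(f(t+1)-\tfrac59\big)_+dt+1 . \]

At almost every $t\in(2,R-3)\setminus S$, Lebesgue's differentiation theorem gives $f(t)\geq\frac15$. By (ii), $(\frac59-f(t))_+\leq(f(t+1)-\frac59)_+$ there. Altogether,
\[ \int_2^{R-3}\big(\tfrac59-f\big)_+\leq\int_0^R\big(f-\tfrac59\big)_++1 . \]
The rest of $[0,R]$ contributes at most $25/9$ to the integral of $(\frac59-f)_+$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix $\epsilon>0$, a function $V$ from Lemma \ref{potential}, and an integer $R>5$. Choose $\chi\in C_c^\infty((\frac14,4))$ equal to $1$ on $[\frac12,2]$, and $\chi_0\in C_c^\infty((\frac12,2))$ equal to $1$ near $1$. Let $A$ be a selfadjoint quantization of $\chi(|\xi|)V$.

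\emph{Step 1: construction of a profile.} Let $K'\geq2$ be a power of $2$, and put $\ell'=\log(1/h)/K'$. Define the uniformly bounded selfadjoint operators
\[ B_j=\frac1{\ell'}\int_{(j-1)\ell'}^{j\ell'}A(t)\,dt,\qquad1\leq j\leq RK'. \]
By \eqref{quasi}, $e^{-itH/h}\psi_h=e^{-it/h}\psi_h+o(1)$ uniformly for $0\leq t\leq R\log(1/h)$. Hence $\langle B_j\psi_h,\psi_h\rangle\to\int V\,d\mu$.

The $B_j$ do not commute. As in proofs of multivariate Golden--Thompson inequalities \cite{SBT}, we compare their sum with a product by complex interpolation. Put
\[ Z_h(z)=\big\langle e^{-zB_{RK'}}\cdots e^{-zB_1}\psi_h,\psi_h\big\rangle . \]
Along a subsequence, $Z_h$ converges locally uniformly to an entire function $Z$. It satisfies
\[ Z(0)=1,\qquad Z'(0)=-RK'\int V\,d\mu,\qquad|Z|\leq1\ \text{ on }i\R . \]

Choose $\beta\in C_c^\infty((-1,1);[0,1])$ whose integer translates sum to $1$. Insert $1=\sum_k\beta(K'B_j-k)$ next to each factor $e^{-zB_j}$. This writes $Z_h$ as a sum of boundedly many terms, indexed by $\mathbf k=(k_1,\dots,k_{RK'})$. Call $\mathbf k$ \emph{negligible} if its term tends to $0$ for every $z$. Since $Z(0)=1$, some index is not negligible.

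Among the indices that are not negligible, choose one that minimizes $\Sigma=\sum_j(k_j-1)/K'$. The spectral theorem gives $|Z(z)|\leq Ce^{-\Sigma\Re z}$ for $\Re z\geq0$. By the Phragm\'en--Lindel\"of principle, applied to $e^{\Sigma z}Z(z)$, we may take $C=1$. Differentiating at $0$ gives $\Sigma\leq RK'\int V\,d\mu$.

Let $f_{K'}$ equal $(k_j+1)/K'$ on $((j-1)/K',j/K']$. These functions are bounded uniformly in $K'$. Let $f_\infty$ be a weak-$*$ limit along a sequence $K'\to\infty$. Then
\begin{equation}\label{mean}
\int_0^Rf_\infty\leq R\int V\,d\mu\leq R\big(\hks(\mu)+\epsilon\big).
\end{equation}

\emph{Step 2: comparison with the matrices $F$.} We have $\chi_0(H)\psi_h=\psi_h+o(1)$ and $[\chi_0(H),B_j]=\O(h)$. By polynomial approximation, $\chi_0(H)$ commutes up to $o(1)$ with any continuous function of $B_j$. So we may insert $\chi_0(H)$ anywhere in the term indexed by $\mathbf k$.

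Take consecutive factors of this term whose times, after conjugation by the propagator, lie in $[0,\rho\log(1/h)]$. Together with $\chi_0(H)$, their product equals $\Op^s$ of the product of the corresponding symbols, up to $o(1)$. For polynomials in the $B_j$ this follows from \eqref{calc} and \eqref{egorov}. The norm bound in \eqref{calc} extends it to smooth functions. The same holds with $\Op^u$ for times in $[-\rho\log(1/h),0]$. On the support of the resulting symbol, the average of $V$ over the $j$th time interval is at most $(k_j+1)/K'$.

Now \eqref{pressure}, applied to a single point, gives $V_{\ell'}\geq-o(1)$. An index with some $k_j+1<0$ is therefore negligible. Hence $f_\infty\geq0$.

Next let $K\geq2$ be a power of $2$, and let $I_1,\dots,I_{2K}\subset[0,R]$ be consecutive intervals of the grid $K^{-1}\mathbb Z$. Choose numbers $\sigma_j>K\int_{I_j}f_\infty$. We claim that the matrices in Proposition \ref{reduce} satisfy
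\begin{equation}\label{notsmall}
\sup_{1/4\leq h\lambda\leq4}\|F\|\not\to0\qquad(h\to0).
\end{equation}
Indeed, for some multiple $K'$ of $K$ we have $\sigma_j>K\int_{I_j}f_{K'}$ for all $j$. Place the origin of time between $I_K$ and $I_{K+1}$. The factors belonging to $I_2,\dots,I_{2K-1}$, with $\chi_0(H)^2$ inserted at the origin, have product
\[ \Op^s(a_-)\Op^u(a_+)+o(1), \]
where $a_\pm$ satisfy the hypotheses of Proposition \ref{reduce}. The other factors are bounded. If \eqref{notsmall} failed, the chosen index would be negligible.

\emph{Step 3: verification of Lemma \ref{profile}.} Put $f=\min(1,f_\infty)$. Let $t\in(2,R-3)$ be irrational, with both $t$ and $t+1$ Lebesgue points of $f_\infty$. Number the grid intervals so that $t\in I_{K-1}$, and hence $t+1\in I_{2K-1}$. Take $\sigma_j=K\int_{I_j}f_\infty+1/K$. We choose $K$ large first, and then let $h\to0$.

Suppose that (i) fails at $t$, and take $l=1$ if the second alternative in its hypothesis holds. Let $Q$ end at $K-1$ and have $n=\lfloor lK\rfloor-2$ elements. The dyadic averages of $f_\infty$ converge in $L^1$, so
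\[ \frac1K\sum_{j\in Q}\min(1,\sigma_j)\longrightarrow\int_{t-l}^tf\qquad(K\to\infty). \]
By Lemma \ref{coding}, the minimum in Theorem \ref{thm1} is at most $M^{-cK}$, with $c>0$ independent of large $K$. Since $f(t+1)<1$, we also have $\sigma_{2K-1}<1$ for large $K$. Both terms in Theorem \ref{thm1} then tend to $0$ with $h$, contradicting \eqref{notsmall}.

Suppose that (ii) fails at $t$. Choose $b\in(f(t),\frac59]$ such that $a=\frac{10}9-b>f(t+1)$. Since $a,b<1$, the same inequalities hold with $f_\infty$ in place of $f$. Let $Q$ end at $K-1$ and have $n_0$ elements. For large $K$ we have $\sigma_j<b$ and $\sigma_{j+K}<a$ for all $j\in Q$. Lemma \ref{coding} and Theorem \ref{thm2} again contradict \eqref{notsmall}.

Lemma \ref{profile} and \eqref{mean} now give
\[ \tfrac59R-4\leq R\big(\hks(\mu)+\epsilon\big). \]
Let $R\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{remark}
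Lemma \ref{profile} is sharp. The periodic profile that equals $0$ for time $1$ and then $1$ for time $5/4$ satisfies (i) and (ii), and it has mean $5/9$. To improve the constant by this method, one would have to exclude that profile.
\end{remark}

\section{An Application: Dimension and Absolute Continuity}\label{appl}

We use two facts about an ergodic invariant probability measure $\nu$ on $S^*X$. It is exact dimensional, of dimension $1+2\hks(\nu)$; this is Young's formula \cite{Yo}, in the version for flows \cite{BW}. If this dimension exceeds $2$, then the projection of $\nu$ to $X$ is absolutely continuous, by a theorem of Ledrappier--Lindenstrauss \cite{LL}.

\begin{corollary}
Let $\mu$ be as in the Main Theorem.

(i) If $Z\subset S^*X$ is a Borel set of Hausdorff dimension at most $D\in[1,3)$, then $\mu(Z)\leq8/(9(3-D))$.

(ii) The weak limit of $|\psi_h|^2dx$ has an absolutely continuous part of mass at least $1/9$.
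\end{corollary}
\begin{proof}
For $0\leq s<1$, let $m(s)$ be the total weight of the ergodic components of $\mu$ with entropy at most $s$. The entropy of $\mu$ is the average of the entropies of its components. Hence $\frac59\leq s\,m(s)+1-m(s)$, that is,
\[ m(s)\leq\frac{4}{9(1-s)} . \]
Components of entropy greater than $(D-1)/2$ give no mass to $Z$, which proves (i).

The weak limit in (ii) is the projection of $\mu$ to $X$. Components of entropy greater than $1/2$ have absolutely continuous projections, and their total weight is $1-m(\frac12)\geq\frac19$.
\end{proof}

\end{document}
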